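# Minkowski's conjecture on products of linear forms holds up to a factor 1.015ⁿ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minkowski's conjecture asserts that every translate of a lattice of determinant 1 in ℝⁿ contains a point y with |y₁⋯yₙ| ≤ 2⁻ⁿ. Chebotarev proved this in 1934 with √2 in place of 2. We prove it with 1.972 in place of 2, in every dimension. We deduce this from the bound 0.5071√n for the covering radius of a stable lattice, where the conjectured sharp bound is 0.5√n. The main step is a monotonicity formula that compares the Gaussian measure on a lattice coset with the theta series of the lattice. The sharp conjectures are not proved here.

## 1. Introduction

For a lattice L ⊂ ℝⁿ of full rank, put

$$M(L)=\sup_{x\in\mathbb R^n}\ \inf_{y\in x+L}|y_1\cdots y_n|,\qquad \mu(L)=\max_{x\in\mathbb R^n}\ \min_{y\in x+L}|y| .$$

Minkowski's conjecture states that M(L) ≤ 2⁻ⁿ det L. Equality holds for ℤⁿ.

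A lattice is *stable* if it has determinant 1 and every nonzero sublattice, of any rank, has determinant at least 1. Shapira and Weiss [SW] reduced Minkowski's conjecture to the conjecture that μ(L) ≤ √n/2 for all stable L. More generally, their argument turns a bound μ ≤ b√n for stable lattices into the bound M(L) ≤ bⁿ det L for all lattices.

### Previous results

Minkowski's conjecture is known for n ≤ 10. This is due to Minkowski, Remak, Dyson, Skubenko, McMullen, Hans-Gill–Raka–Sehmi and Kathuria–Raka; see [Mc, KR].

For general n, Chebotarev proved M(L) ≤ 2^{−n/2} det L. Mordell, Davenport, Woods, Bombieri, Skubenko and others improved this by subexponential factors; see [GL].

For stable lattices, Regev and Stephens-Davidowitz [RS2] proved μ(L) = O(√n log n). Letwin, Reis and Rothvoss [LRR] obtained μ(L) ≤ √(2e/π)·√n ≈ 1.316√n. Neither bound improves on Chebotarev's.

A stronger bound follows by combining results on the slicing problem. Suppose that every even log-concave probability density f on ℝⁿ has entropy at least cn + ½ log det Cov f. The reduction in [RS2], with Magazinov's inequality [Ma], then gives μ(L) ≤ √3 e^{−c}√n for stable L. The recently announced entropy theorem [O] gives c = 1, and hence

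$$\mu(L)\le 0.638\sqrt n\quad(L\text{ stable}),\qquad M(L)\le 1.569^{-n}\det L .$$

Kipp and Milman [KM] give another proof of the slicing theorem and record the sharp even constant c = ½ log 12 ≈ 1.2425 as conjectural. I have not checked their numerical constant for even densities. To match the results below by this route, one would need c > 1.2285, which is within 0.014 of the conjectured optimum.

### New results

Define

$$J=\int_0^1\frac{4(1-u)}{9-4u+11u^2}\,du=\frac{36}{11\sqrt{95}}\arccos\frac7{12}-\frac4{11}\log\frac43=0.21369\ldots,$$

$$\kappa=\frac{e^{-J}}{\pi}=0.25706\ldots .$$

Then √κ < 0.5071 and 1/√κ > 1.972.

**Theorem 1.** For every n and every lattice L ⊂ ℝⁿ,

$$M(L)\le\kappa^{n/2}\det L<1.972^{-n}\det L .$$

This bound exceeds the conjectured one by a factor less than 1.0141ⁿ, which is less than 2 for n ≤ 49. In particular, a totally real number field of degree n and discriminant D has Euclidean minimum less than 1.972⁻ⁿ√D.

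**Theorem 2.** Every stable lattice L ⊂ ℝⁿ satisfies μ(L) ≤ √(κn).

Both theorems follow from an inequality for theta series. For a symmetric matrix A, write A[v] = vᵀAv. For positive definite Q, let

$$\Theta_x(Q)=\sum_{y\in x+L}e^{-Q[y]/2}.$$

The *discrete Gaussian* on x + L gives the point y probability e^{−Q[y]/2}/Θₓ(Q).

**Theorem 3.** For every lattice L ⊂ ℝⁿ, every x ∈ ℝⁿ and every positive definite Q, the discrete Gaussian Y on x + L satisfies

$$\det \mathbb E\,YY^{T}\le\kappa^n(\det L)^2\,\Theta_0(Q)^2 .$$

The example L = ℤⁿ, x = (½,…,½), Q = tI with t → ∞ shows that κ cannot be replaced by a number below 1/4 in any of the three theorems.

### The method

A related use of theta series appears in the analysis of wiretap lattice codes by Oggier, Solé and Belfiore [OSB]. They split a lattice into cosets of a sublattice, their basic example being L/2L. They then use Poisson summation to control the Gaussian mass of every coset by a centred theta series, which they study as a function of the noise level.

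We control the *second moments* on a coset by the centred theta series, and we let the whole noise covariance Q⁻¹ vary. Conditioning on the coset label modulo 2L gives moment inequalities (Section 2). These show that a certain potential does not decrease when noise is added in a suitable direction (Section 4). Poisson summation evaluates the potential in the limit of infinite noise (Section 3).

Apart from textbook facts, the only result used without proof is the theorem of Shapira and Weiss stated in Section 5.

## 2. Moment inequalities

Fix L, x and Q. Let Y and X be independent discrete Gaussians on x + L and on L respectively, with the same Q. Put

$$C=\mathbb E\,YY^T,\qquad S=\mathbb E\,XX^T .$$

Both matrices are positive definite. We have 𝔼X = 0, but Y need not be centred. The symbol ⪯ denotes the positive semidefinite order.

**Lemma 4.**

(a) S ⪯ C.

(b) For every symmetric A,
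$$\operatorname{Var}A[Y]+\operatorname{Var}A[X]\ge4\operatorname{tr}(ACAS).$$

(c) For all u, v ∈ ℝⁿ,
$$\operatorname{Cov}\big(\langle u,X\rangle^2,\langle v,X\rangle^2\big)\ge0 .$$

(d) For all positive semidefinite A and B,
$$\operatorname{Var}A[Y]+\operatorname{Var}B[X]\ge\operatorname{tr}\big((A+B)S(A+B)S\big).$$

Parts (a) and (c), and the use of the change of variables below to prove inequalities, are due to Regev and Stephens-Davidowitz [RS1]. The change of variables itself is the classical addition formula for theta functions. Part (d) uses Hoeffding's decomposition of a function of two independent variables.

*Proof.* Put P = Y + X and P′ = Y − X. The map (y,w) ↦ (y+w, y−w) is a bijection from (x+L) × L onto

$$\{(p,p')\in(x+L)^2:\ p-p'\in2L\}.$$

Moreover Q[y] + Q[w] = (Q[p] + Q[p′])/2. Let γ be the common class of P and P′ modulo 2L. It follows that **P and P′ are independent and identically distributed given γ**. Hence every real polynomial f satisfies

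$$\mathbb E\,f(P)f(P')=\mathbb E\Big[\big(\mathbb E[f(P)\mid\gamma]\big)^2\Big]\ge\big(\mathbb E f(P)\big)^2. \tag{1}$$

(a) Take f(p) = ⟨u,p⟩. The left side of (1) is C[u] − S[u].

(b) Take f(p) = A[p]. Then f(P) and f(P′) are A[Y] + A[X] ± 2YᵀAX. Since 𝔼YᵀAX = 0, inequality (1) reads

$$\operatorname{Var}\big(A[Y]+A[X]\big)\ge4\,\mathbb E(Y^TAX)^2=4\operatorname{tr}(ACAS).$$

Now use the independence of X and Y.

(c) Apply (b) with x = 0 and A = (uvᵀ + vuᵀ)/2. This gives

$$\operatorname{Var}\big(\langle u,X\rangle\langle v,X\rangle\big)\ge S[u]\,S[v]+(u^TSv)^2 .$$

Equivalently, Cov(⟨u,X⟩², ⟨v,X⟩²) ≥ 2(uᵀSv)².

(d) Put D = A + B and

$$Z=A[Y]-B[X]=\tfrac14(A-B)[P]+\tfrac14(A-B)[P']+\tfrac12P^TDP' .$$

By independence, Var Z is the left side of (d). Let m and V be the mean and covariance of P given γ, and put

$$T=\tfrac12(P-m)^TD(P'-m).$$

Given γ, the difference Z − T is a function of P plus a function of P′. Also, T has conditional mean zero given (γ,P), and likewise given (γ,P′). So T and Z − T are uncorrelated given γ. Therefore

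$$\operatorname{Var}Z\ge\mathbb E\operatorname{Var}(Z\mid\gamma)\ge\mathbb E\,T^2=\tfrac14\,\mathbb E\operatorname{tr}(DVDV).$$

Since X = (P − P′)/2, we have 𝔼V = 2S. The function V ↦ tr(DVDV) is convex, because it is the squared Frobenius norm of D^{1/2}VD^{1/2}. Jensen's inequality gives Var Z ≥ tr(DSDS). ∎

## 3. Large noise

Keep L and x fixed, and regard C and S as functions of Q.

**Lemma 5.** For every positive definite Q₀ there are c₁, c₂ > 0 such that

$$c_1Q^{-1}\preceq C(Q)\preceq c_2Q^{-1}\qquad\text{whenever }0\prec Q\preceq Q_0 .$$

*Proof.* Let F be a fundamental parallelepiped of L, and let ρ² be the supremum of Q₀[u] over u ∈ F. Let U be uniform on F and independent of Y. Put Z = Q^{1/2}Y and Z′ = Q^{1/2}(Y+U), so that |Z − Z′| ≤ ρ.

The density of Z′ at z′ is proportional to e^{−|z|²/2}, where z is the point of Q^{1/2}(x+L) whose cell z + Q^{1/2}F contains z′. We have

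$$\tfrac12|z'|^2-\rho^2\le|z|^2\le2|z'|^2+2\rho^2 .$$

After normalisation, this density therefore lies between b₁e^{−|z′|²} and b₂e^{−|z′|²/4}, where b₁, b₂ > 0 depend only on n and ρ.

The upper bound shows that 𝔼|Z|² is bounded uniformly in Q. The lower bound shows that, for every unit vector v,

$$\mathbb E\langle v,Z\rangle^2\ge\Pr\big(|\langle v,Z'\rangle|\ge\rho+1\big)\ge c_1>0 .$$

Since 𝔼ZZᵀ = Q^{1/2}CQ^{1/2}, the lemma follows. ∎

**Lemma 6.** As ‖Q‖ → 0 through positive definite matrices,

$$\Theta_0(Q)\sqrt{\det Q}\to\frac{(2\pi)^{n/2}}{\det L},\qquad Q^{1/2}CQ^{1/2}\to I,\qquad Q^{1/2}SQ^{1/2}\to I .$$

*Proof.* Let L\* be the dual lattice. For ξ ∈ ℝⁿ, Poisson summation gives

$$\sum_{y\in x+L}e^{-Q[y]/2+\langle\xi,Q^{1/2}y\rangle}
=\frac{(2\pi)^{n/2}e^{|\xi|^2/2}}{\det L\,\sqrt{\det Q}}
\sum_{k\in L^*}e^{-2\pi^2Q^{-1}[k]}\,e^{2\pi i(\langle k,x\rangle-\langle Q^{-1/2}k,\xi\rangle)} .$$

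Consider the part of the last sum with k ≠ 0. At ξ = 0, this part and its ξ-derivatives of order at most two are bounded by a constant times

$$\sum_{k\in L^*\setminus\{0\}}\big(1+Q^{-1}[k]\big)e^{-2\pi^2Q^{-1}[k]} .$$

This tends to 0, because Q⁻¹[k] ≥ |k|²/‖Q‖. Now take the value and the Hessian of the identity at ξ = 0, both for the given x and for x = 0. ∎

## 4. The monotonicity formula

### The potential

Define continuous functions on [0,1] by

$$\eta(r)=\begin{cases}0,&r\le\frac13,\\[2pt]1-\sqrt{\dfrac{1-r}{2r}},&r\ge\frac13,\end{cases}
\qquad\lambda(r)=\frac59+\frac49\,\eta(r)^2,\qquad a(r)=\frac1{1+r\lambda(r)} .$$

Put

$$\varphi(r)=\int_0^r\lambda(s)a(s)\,ds .$$

Then 0 ≤ η ≤ 1, ½ ≤ a ≤ 1 and φ ≥ 0. Moreover

$$\varphi'=\lambda a,\qquad 1-r\varphi'=a,\qquad 2r(1-\eta)^2\le1-r. \tag{2}$$

To compute φ(1), use

$$d\log(1+r\lambda)=d\varphi+\frac{d\lambda}{\lambda+1/r}.$$

The function λ is constant on [0,⅓]. On [⅓,1] put u = 1 − η, which runs from 1 to 0. Then

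$$\frac1r=1+2u^2,\qquad d\lambda=-\frac89(1-u)\,du,\qquad\lambda+\frac1r=\frac29\,(9-4u+11u^2).$$

Since λ(1) = 1, we get

$$\varphi(1)=\log2-J,\qquad\text{so}\qquad\kappa=\frac{e^{\varphi(1)}}{2\pi}. \tag{3}$$

By Lemma 4(a), the matrix R = C^{−1/2}SC^{−1/2} has its eigenvalues in (0,1]. Define

$$\Psi(Q)=\log\det C+\operatorname{tr}\varphi(R)-2\log\Theta_0(Q),\qquad
A(Q)=C^{-1/2}\,a(R)\,C^{-1/2}.$$

The matrix A(Q) depends continuously on Q, and

$$\tfrac12C^{-1}\preceq A(Q)\preceq C^{-1}. \tag{4}$$

The function Ψ is continuously differentiable. To see this, extend φ to a C¹ function on ℝ. Then R ↦ tr φ(R) is C¹, with differential tr(φ′(R) dR). This is clear for polynomials, and it follows in general by C¹ approximation on compact intervals.

**Proposition 7.** At every Q, the derivative of Ψ in the direction A = A(Q) is at most 0.

*Proof.* Choose a basis u₁,…,uₙ of ℝⁿ such that, at the given Q,

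$$u_i^TCu_j=\delta_{ij},\qquad u_i^TSu_j=r_i\delta_{ij}.$$

The rᵢ are the eigenvalues of R. Write aᵢ, λᵢ, ηᵢ for the values of a, λ, η at rᵢ, and put Yᵢ = ⟨uᵢ,Y⟩ and Xᵢ = ⟨uᵢ,X⟩. Then A = Σ aᵢuᵢuᵢᵀ. Define also the positive semidefinite matrix

$$B=\sum_i\eta_ia_i\,u_iu_i^T .$$

*Step 1: the derivative.* Let a dot denote differentiation along Q + εA at ε = 0, with the uᵢ held fixed. Put Cᵢⱼ = uᵢᵀCuⱼ and Sᵢⱼ = uᵢᵀSuⱼ. Differentiating the Gaussian weights gives

$$\dot C_{ii}=-\tfrac12\operatorname{Cov}(Y_i^2,A[Y]),\qquad
\dot S_{ii}=-\tfrac12\operatorname{Cov}(X_i^2,A[X]),\qquad
\frac{\dot\Theta_0}{\Theta_0}=-\tfrac12\sum_ia_ir_i .$$

Replacing C and S by (Cᵢⱼ) and (Sᵢⱼ) changes log det C by a constant and preserves the eigenvalues of R. At ε = 0 these two matrices are I and diag(rᵢ). So the derivative of log det C + tr φ(R) is

$$\sum_i\Big[\big(1-r_i\varphi'(r_i)\big)\dot C_{ii}+\varphi'(r_i)\dot S_{ii}\Big]
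=\sum_i\big[a_i\dot C_{ii}+\lambda_ia_i\dot S_{ii}\big],$$

by (2). Put Gᵢⱼ = Cov(Xᵢ², Xⱼ²). Since G is symmetric, we obtain

$$-2\dot\Psi=\operatorname{Var}A[Y]+\sum_{i,j}\frac{\lambda_i+\lambda_j}2\,a_ia_jG_{ij}-2\sum_ia_ir_i. \tag{5}$$

*Step 2: the cross terms.* We have

$$\frac{\lambda_i+\lambda_j}2=\frac59+\frac49\cdot\frac{\eta_i^2+\eta_j^2}2\ge\frac59+\frac49\,\eta_i\eta_j .$$

Every Gᵢⱼ is nonnegative, by Lemma 4(c). So the double sum in (5) is at least (5/9) Var A[X] + (4/9) Var B[X]. Hence

$$-2\dot\Psi\ge\frac59\big(\operatorname{Var}A[Y]+\operatorname{Var}A[X]\big)+\frac49\big(\operatorname{Var}A[Y]+\operatorname{Var}B[X]\big)-2\sum_ia_ir_i .$$

*Step 3: the variance bounds.* By the choice of basis,

$$\operatorname{tr}(ACAS)=\sum_ia_i^2r_i,\qquad
\operatorname{tr}\big((A+B)S(A+B)S\big)=\sum_ia_i^2(1+\eta_i)^2r_i^2 .$$

Apply Lemma 4(b) and (d), and write aᵢ = aᵢ²(1 + rᵢλᵢ) in the last sum of Step 2. This gives

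$$\begin{aligned}
-2\dot\Psi&\ge\sum_ia_i^2r_i\Big[\frac{20}9+\frac49(1+\eta_i)^2r_i-2-\frac{10+8\eta_i^2}{9}\,r_i\Big]\\
&=\frac29\sum_ia_i^2r_i\Big[1-r_i-2r_i(1-\eta_i)^2\Big].
\end{aligned}$$

Each bracket is nonnegative by (2). ∎

### Proof of Theorem 3

Fix a positive definite Q₀. By Peano's existence theorem, the equation

$$Q'(\tau)=-A(Q(\tau)),\qquad Q(0)=Q_0$$

has a maximal forward solution in the open cone of positive definite matrices. Along it, Q(τ) ⪯ Q₀.

By (4) and Lemma 5, there are k₁, k₂ > 0 such that k₁Q ⪯ A(Q) ⪯ k₂Q along the solution. Integrating the resulting inequalities for Q(τ)[v], for each vector v, gives

$$e^{-k_2\tau}Q_0\preceq Q(\tau)\preceq e^{-k_1\tau}Q_0 .$$

On bounded time intervals the solution thus stays in a compact subset of the cone. So it exists for all τ ≥ 0, and ‖Q(τ)‖ → 0.

By Proposition 7, Ψ(Q(τ)) is nondecreasing in τ. By Lemma 6, as τ → ∞, all eigenvalues of R tend to 1 and

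$$\frac{\det C}{\Theta_0(Q)^2}\to\frac{(\det L)^2}{(2\pi)^n}.$$

Using (3), we conclude that

$$\Psi(Q_0)\le n\varphi(1)-n\log(2\pi)+2\log\det L=n\log\kappa+2\log\det L .$$

Since φ ≥ 0, this proves Theorem 3. ∎

## 5. Covering radii and products of linear forms

### Proof of Theorem 2

We optimise over the stable lattices and treat the boundary by induction, following the strategy of [SW] and [RS2]. Assume the theorem in all dimensions below n. For n = 1 this assumption is empty.

Let 𝒦 be the set of cosets Γ = x + L, where L ⊂ ℝⁿ is stable. Stability is a closed condition, and the nonzero vectors of a stable lattice have length at least 1. By Mahler's criterion, 𝒦 is a compact subset of the space of translates of lattices of determinant 1.

For Γ ∈ 𝒦 and t ≥ 1, put

$$\theta_t(\Gamma)=\sum_{y\in\Gamma}e^{-t|y|^2/2},\qquad\delta(\Gamma)=\min_{y\in\Gamma}|y|^2 .$$

We must show that δ ≤ κn on 𝒦. Each θₜ is continuous on 𝒦. Let β be the maximum of θ₁ on 𝒦. Then

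$$e^{-t\delta(\Gamma)/2}\le\theta_t(\Gamma)\le\beta e^{-(t-1)\delta(\Gamma)/2}, \tag{6}$$

and every stable lattice L satisfies

$$\theta_t(L)\le1+\beta e^{-(t-1)/2}. \tag{7}$$

Let Γₜ = xₜ + Lₜ minimise θₜ on 𝒦. We claim that

$$\delta(\Gamma_t)\le\kappa n\,\big(1+\beta e^{-(t-1)/2}\big)^{2/n}. \tag{8}$$

*Case 1: Lₜ has a sublattice L′ of determinant 1 and rank k, with 0 < k < n.*

Then L′ is stable in its span. It is also primitive, since otherwise its saturation would have determinant less than 1.

Let L″ be the projection of Lₜ onto the orthogonal complement of L′. It has determinant 1. Each sublattice of L″ has the same determinant as its preimage in Lₜ, so L″ is stable too.

Given a point of ℝⁿ, first approximate its projection by a point of L″. Lift that point to Lₜ, and then correct it by an element of L′. With the induction hypothesis, this shows that

$$\mu(L_t)^2\le\mu(L')^2+\mu(L'')^2\le\kappa k+\kappa(n-k)=\kappa n .$$

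So (8) holds.

*Case 2: every sublattice of Lₜ of rank k, with 0 < k < n, has determinant greater than 1.*

These determinants are lengths of vectors in the lattices ⋀ᵏLₜ, so they are bounded away from 1. Hence e^{εH}Lₜ is stable for every traceless symmetric H and all sufficiently small |ε|.

Let Y be the discrete Gaussian on Γₜ with Q = tI, and let C = 𝔼YYᵀ. By minimality,

$$0=\frac d{d\varepsilon}\Big|_{\varepsilon=0}\log\theta_t(e^{\varepsilon H}\Gamma_t)=-t\operatorname{tr}(HC).$$

This holds for all traceless symmetric H, so C is a scalar matrix. Theorem 3 now gives

$$\delta(\Gamma_t)\le\mathbb E|Y|^2=n(\det C)^{1/n}\le\kappa n\,\theta_t(L_t)^{2/n}.$$

Together with (7), this proves (8).

Finally, let Γ ∈ 𝒦 be arbitrary. From θₜ(Γₜ) ≤ θₜ(Γ) and (6), we get

$$\Big(1-\frac1t\Big)\delta(\Gamma)\le\delta(\Gamma_t)+\frac{2\log\beta}t .$$

Insert (8) and let t → ∞. This gives δ(Γ) ≤ κn. ∎

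### Proof of Theorem 1

We use the following published result.

**Theorem (Shapira–Weiss [SW, Theorem 1.1]).** Let L ⊂ ℝⁿ be a lattice of determinant 1. The closure of its orbit under the group of positive diagonal matrices of determinant 1 contains a stable lattice.

By scaling, assume that det L = 1. Then there are a stable lattice L₀, positive diagonal matrices Dⱼ of determinant 1, and matrices gⱼ → I such that DⱼL = gⱼL₀. By Theorem 2,

$$\mu(D_jL)\le\|g_j\|\,\mu(L_0)\le\|g_j\|\sqrt{\kappa n},$$

where ‖·‖ is the operator norm.

Given x ∈ ℝⁿ and j, choose y ∈ x + L with |Dⱼy| ≤ μ(DⱼL). The matrix Dⱼ preserves the product of the coordinates. The inequality of arithmetic and geometric means therefore gives

$$|y_1\cdots y_n|\le\Big(\frac{|D_jy|^2}n\Big)^{n/2}\le\|g_j\|^n\kappa^{n/2}.$$

Letting j → ∞ gives M(L) ≤ κ^{n/2}. ∎

## 6. What remains open

Section 5 does not use the value of κ. So Theorem 3 with κ = 1/4 would imply both the sharp covering bound for stable lattices and Minkowski's conjecture.

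The present argument does not reach that value. Take L = ℤⁿ, x = (½,…,½) and diagonal matrices. Lemma 4(b) is then an equality, because sign changes permute the classes modulo 2L transitively. The proof of Lemma 4(d), however, discards the conditional variance of Z − T, which is positive in this example. The gap that remains is between κ = 0.25706… and 0.25.
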